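# On the Maximal Rate of the Efimov Effect for $N$ Particles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bound states of finitely many bosons or distinguishable particles with short-range forces never accumulate faster than in the three-body Efimov effect. As $z\to0$, the number of eigenvalues at distance more than $z$ below the essential spectrum is at most $(\mathcal A+o(1))|\log z|$, where $\mathcal A$ depends only on the masses and the dimension. This holds for any number of particles, in every dimension and for arbitrary many-body forces. No assumption is made on bound states or virtual levels of the subsystems.

## 1. Introduction

We prove two statements about $N$-particle Schrödinger operators with short-range forces. The first is that Efimov's logarithmic law is the fastest possible accumulation of bound states. The second, on which the first rests, is a doubling inequality at the threshold that holds uniformly on all large length scales.

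Let $\Sigma$ be the bottom of the essential spectrum, and let $\mathcal N(z)$ be the number of eigenvalues below $\Sigma-z$. Efimov [6] discovered that $\mathcal N$ is unbounded for three particles in $\mathbb R^3$ whose pairs have zero-energy resonances. Yafaev [27] gave the first proof, and variational proofs are due to Ovchinnikov and Sigal [20] and to Tamura [24]. Sobolev [23], see also [25], established the law
$$\lim_{z\to0^+}\frac{\mathcal N(z)}{|\log z|}=\mathcal A_0, \tag{1.1}$$
with a constant that does not depend on the shape of the potentials.

Many other systems are now known or expected to have infinitely many bound states. Wang [26] proved a lower bound $c|\log z|$ for $N\ge4$ when $\Sigma$ is a resonant three-cluster threshold. Nishida and Tan [18] predicted (1.1) for many-body forces and in mixed dimensions. Three resonant fermions in the plane follow the slower law $\log|\log z|$, see [17, 8]. Our starting point is the theorem of Rau and Schulz [21] that four bosons in the plane with resonant three-body forces have infinitely many bound states. For that system Nishida [16] predicted the rate $|\log z|^{1/2}$. For conditions that exclude the effect we refer to [7, 2], and for a recent zero-range model to [3].

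Each of these results treats a prescribed pattern of resonances. For general $N$ the patterns can be nested to any depth, because a resonant subsystem may itself consist of resonant subsystems. No description of the resulting threshold behavior is available. Nishida closes [16] by asking which further accumulation laws short-range systems can produce. We know of no earlier upper bound of order $|\log z|$, or of any power of it, that is valid for general $N$.

We settle the upper end of Nishida's question for bosons and distinguishable particles. Theorem 3.1 states that
$$\limsup_{z\to0^+}\frac{\mathcal N(z)}{|\log z|}\le\mathcal A \tag{1.2}$$
for all short-range interactions, with $\mathcal A$ independent of the potentials. By (1.1) the order is optimal. The bound remains true for potentials of size $M|y|^{-2}$ at infinity, with $\mathcal A$ depending also on $M$. In this form it extends the logarithmic bound of Kirsch and Simon [11] for one particle to any number of particles.

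Geometric localization, in the tradition of [22, 5], loses one logarithm for each level of subsystems and gives only $|\log z|^{N-1}$. The loss can be real: if the *repulsive* part of one pair potential decays slightly more slowly than $|y|^{-2}$, three particles can have $|\log z|^2$ bound states (Proposition 3.5). A proof of (1.2) must show that a subsystem cannot keep many states of almost zero energy over many scales. We do this by following a determinant from scale to scale. Each such state lowers the determinant by a fixed factor at each step, while the doubling inequality limits how much the determinant can grow.

Determinants of quadratic forms along a sequence of scales are familiar from the theory of harmonic functions of polynomial growth [4, 13, 12]. Our proof of the doubling inequality is a chaining argument, related in spirit to the use of remote balls in [9].

We do not prove that the limit in (1.1) exists for general $N$. For fermions we obtain in general only the bound $|\log z|^{N-1}$.

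### 1.1. Structure of the Paper

Section 2 introduces the operators and some standard tools. Section 3 states the results and derives the main theorem from three lemmas, which are proved in Sections 4, 5 and 6. Section 7 treats arbitrary permutation symmetry. Appendix A contains the example with $|\log z|^2$ bound states.

## 2. Preliminaries

**Definition 2.1 (Short-Range Potentials).** Let $V$ be a real function on a Euclidean space such that $|V|$ is form bounded with respect to $-\Delta$ with relative bound zero. We call $V$ *admissible with constant $M$* if, for some $R>0$,
$$|V(y)|\le M|y|^{-2}\qquad\text{for }|y|\ge R.$$
We call $V$ *short-range* if $|y|^2V(y)\to0$ as $|y|\to\infty$.

Every short-range potential is admissible with $M=1$. The potentials considered in [21] are short-range in this sense.

### 2.1. Center of Mass Coordinates

For $N$ particles in $\mathbb R^d$ with masses $m_i$, let
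$$X=\Big\{x\in(\mathbb R^d)^N:\ \sum_i m_ix_i=0\Big\}$$
with the scalar product $\sum_i2m_i\,x_i\cdot x_i'$. The kinetic energy is then $-\Delta$. For a partition $a$ of the particles into clusters, let $X^a\subset X$ consist of the configurations in which each cluster has its center of mass at the origin. A translation invariant force among a group of particles is a function on $X^a$, where that group is the only nontrivial cluster of $a$.

We work in the more general framework of Agmon [1], which also covers external potentials and mixed dimensions. Let $X\neq\{0\}$ be a Euclidean space. Let $(X^a)_{a\in\mathcal I}$ be a finite family of distinct subspaces that is closed under sums and contains $X^{a_{\min}}=\{0\}$ and $X^{a_{\max}}=X$. We write $x^a$ for the orthogonal projection of $x$ onto $X^a$, and $b\le a$ if $X^b\subset X^a$.

Given admissible potentials $V_a$ on $X^a$, with $V_{a_{\min}}=0$, put
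$$H^a=-\Delta+V^a\quad\text{on }L^2(X^a),\qquad V^a(x)=\sum_{b\le a}V_b(x^b).$$
The form domain is $H^1(X^a)$, and $H^{a_{\min}}$ is the number $0$. The full operator is $H=H^{a_{\max}}$. We define
$$\Sigma=\min_{a\ne a_{\max}}\inf\sigma(H^a)\le0. \tag{2.1}$$
By the HVZ theorem, $\Sigma$ is the bottom of the essential spectrum of $H$. For $z>0$, let $\mathcal N(z)$ be the dimension of the spectral subspace of $H$ for $(-\infty,\Sigma-z)$.

### 2.2. Notation and Standard Tools

A dilation leaves $M$ unchanged and multiplies all energies by a constant. We therefore assume $R=1$ for all potentials. A constant is *structural* if it depends only on $X$, the subspaces $X^a$ and $M$. The letters $C,c$ denote positive structural constants. Any further dependence is displayed, as in $C(\lambda)$. Functions are real-valued except in Section 7.

For $E\le\Sigma$ let $L^a=H^a-E$, with quadratic form $q^a$. Then
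$$q^a\ge0\qquad\text{for }a\ne a_{\max}.$$
We take $E=\Sigma$ except in Section 5, and we drop the index $a$ when it is fixed. For open $\Omega\subset X^a$, let $L_\Omega$ be the operator with form $q$ on $H^1_0(\Omega)$. It has compact resolvent if $\Omega$ is bounded. We write $\|\cdot\|_\Omega$ for the norm of $L^2(\Omega)$.

In $X^a$ we use the radii, balls and shells
$$r_j=2^j,\qquad B_j=\{|x|<r_j\},\qquad A_j=\{r_{j-2}<|x|<r_j\}.$$
We let $n^a_j(\lambda)$ be the number of eigenvalues of $L^a_{B_j}$ that are at most $\lambda r_j^{-2}$. The number $m^a_j(\lambda)$ is defined in the same way with $A_j$ in place of $B_j$.

**Positivity.** For $a\ne a_{\max}$, the operator $e^{-tL_\Omega}$, extended by zero outside $\Omega$, is a positivity preserving contraction. On nonnegative functions it increases when $\Omega$ is enlarged or when a bounded nonnegative function is subtracted from the potential. See [19, Chapters 2 and 4].

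**Localization.** For bounded Lipschitz $\eta$ one has
$$q[\eta\psi]=q[\eta^2\psi,\psi]+\int|\nabla\eta|^2\psi^2. \tag{2.2}$$
If $\sum_i\eta_i^2=1$ on the support of $\psi$, summing gives the IMS formula
$$\sum_iq[\eta_i\psi]=q[\psi]+\int\sum_i|\nabla\eta_i|^2\psi^2. \tag{2.3}$$
If $q\ge0$ and finitely many Lipschitz functions satisfy only $\sum_if_i^2\le1$, then
$$\sum_iq[f_i\psi]\le2q[\psi]+2\int\sum_i|\nabla f_i|^2\psi^2. \tag{2.4}$$
To see this, apply (2.3) to the functions $\eta_i=f_i/\sqrt2$ together with $\eta_0=(1-\sum_i\eta_i^2)^{1/2}$. One has $|\nabla\eta_0|^2\le\sum_i|\nabla\eta_i|^2$ and $q[\eta_0\psi]\ge0$.

**The dyadic partition.** A large structural integer $s\ge1$ is fixed at the end of Section 5. For $i\ge s$ and $r_{i-1}\le|x|\le r_i$, set
$$\chi_i=\cos\vartheta,\qquad\chi_{i+1}=\sin\vartheta,\qquad\vartheta=\tfrac\pi2\big(|x|/r_{i-1}-1\big).$$
Let $\chi_s=1$ on $B_{s-1}$, and let these functions vanish elsewhere. Then $\sum_{i\ge s}\chi_i^2=1$ and $|\nabla\chi_i|\le2\pi/r_i$. The function $\chi_i$ vanishes outside $\Omega_i$, where
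$$\Omega_s=B_s,\qquad\Omega_i=A_i\quad(i>s).$$
By (2.3), every compactly supported $\psi\in H^1$ satisfies
$$q[\psi]\ge\sum_{i\ge s}\Big(q[\chi_i\psi]-40\,r_i^{-2}\|\chi_i\psi\|^2\Big). \tag{2.5}$$

## 3. Main Theorem

**Theorem 3.1.** *There is a constant $\mathcal A$, depending only on $X$, the subspaces $X^a$ and $M$, with the following properties.*

*(i) If all $V_a$ are admissible with constant $M$, then*
$$\limsup_{z\to0^+}\frac{\mathcal N(z)}{|\log z|}\le\mathcal A.$$
*In particular, for $N$ particles in $\mathbb R^d$ with short-range forces this holds with a constant that depends only on $d$ and the masses.*

*(ii) If $|V_a(y)|\le M(1+|y|)^{-2}$ for all $a$ and $y$, then*
$$\mathcal N(z)\le\mathcal A\big(1+\log_+(1/z)\big)\qquad\text{for all }z>0.$$

**Corollary 3.2.** *If $H$ has infinitely many eigenvalues $E_1\le E_2\le\dots$ below $\Sigma$, then*
$$\limsup_{n\to\infty}(\Sigma-E_n)^{1/n}\le e^{-1/\mathcal A}<1.$$

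*Proof.* Apply part (i) to the inequality $n\le\mathcal N\big((\Sigma-E_n)/2\big)$. ∎

**Remark 3.3.** The theorem applies to every symmetry sector whose threshold equals $\Sigma$. This includes bosons, since the infimum of each $q^a$ is approached by nonnegative symmetric functions. In particular it covers the operator of [21], with or without additional pair forces. The dependence on the masses cannot be removed, because $\mathcal A_0$ in (1.1) is unbounded for two heavy particles and a light one [15].

In other sectors the threshold may lie above $\Sigma$. Let $G$ be a group of permutations of identical particles that leaves the family of potentials invariant, and let $\pi$ be a finite-dimensional unitary representation of $G$. Let $G^a$ be the subgroup that maps each cluster of $a$ to itself. Restrict $H^a$ to the vector-valued functions with
$$\psi(gx)=\pi(g)\psi(x)\qquad\text{for }g\in G^a,$$
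and define $\Sigma_\pi$ and $\mathcal N_\pi(z)$ as before from these restrictions. Then $\Sigma_\pi$ is the HVZ threshold of the sector [10]. This setting includes fermions, with or without spin.

**Theorem 3.4 (Arbitrary Statistics).** *Consider $N\ge2$ particles. Assume that each $V_a$ is form bounded as in Definition 2.1, tends to zero at infinity, and satisfies $V_a(y)\ge-M|y|^{-2}$ for large $|y|$. Then $\mathcal N_\pi(z)=O(|\log z|^{N-1})$ as $z\to0^+$.*

Theorem 3.4 needs only a lower bound on the tails, whereas Theorem 3.1 uses an upper bound as well. This is necessary.

**Proposition 3.5.** *Let $0<\varepsilon<2$. There is a system of three particles on the line, with smooth bounded potentials satisfying*
$$-M|y|^{-2}\le V_a(y)\le M|y|^{-2+\varepsilon}\qquad(|y|\ge1),$$
*for which $\mathcal N(z)\ge c(\varepsilon)|\log z|^2$ for small $z$.*

The proof of Theorem 3.1 has three steps. **Step 1** compares a system on a shell with its subsystems on a ball.

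**Lemma 3.6 (Reduction to Subsystems).** *Let $a\ne a_{\min}$ and $j\ge s$. Then $L^a_{A_j}\ge-Cr_j^{-2}$, and for every $\lambda>0$,*
$$m^a_j(\lambda)\le C(\lambda)\sum_{b<a}n_j^b(\lambda+C).$$

**Step 2** shows that a function of small energy cannot grow quickly from one ball to the next. Define the quadratic forms
$$K_j[\psi]=r_j^{-2}\|\psi\|^2_{B_j}.$$

**Lemma 3.7 (Doubling Inequality at the Threshold).** *Let $a\ne a_{\min},a_{\max}$ and $j\ge s$. Then*
$$K_{j+1}\le C\,(q^a+K_j)\qquad\text{on }H^1(X^a).$$

**Step 3** uses Lemma 3.7 to show that, on average over the scales, a ball holds no more low-energy states than a shell, up to a constant factor.

**Lemma 3.8 (Averaged Count).** *Let $a\ne a_{\min},a_{\max}$ and $\lambda>0$. There is $\Lambda=\Lambda(\lambda)$ such that, for all $J\ge s$,*
$$\sum_{j=s}^Jn_j^a(\lambda)\le C(\lambda)\Big(J+\sum_{j=s+2}^{J+2}m_j^a(\Lambda)\Big)+C'.$$
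*The constant $C'$ may depend on $\lambda$ and on the potentials, but not on $J$. Under the hypothesis of Theorem 3.1(ii) one can take $C'=0$.*

These lemmas imply the main theorem.

*Proof of Theorem 3.1.* We first show that, for $a\ne a_{\max}$ and all $\lambda>0$,
$$\sum_{j=s}^Jn_j^a(\lambda)\le C(\lambda)J+C', \tag{3.1}$$
with $C'$ as in Lemma 3.8. For $a=a_{\min}$ this holds because $n_j^a\le1$. If it holds for all $b<a$, then Lemmas 3.8 and 3.6 give it for $a$. This proves (3.1) by induction.

Now let $a=a_{\max}$. By Lemma 3.6, the $i$-th term in (2.5) is at least $-C_0r_i^{-2}\|\chi_i\psi\|^2$ for $i>s$, with $C_0$ structural. Let $J$ be the smallest integer with $J\ge s$ and $C_0r_J^{-2}\le z$. Then
$$J\le C\big(1+\log_+(1/z)\big).$$

Let $\psi\in C_c^\infty(X)$. Suppose that, for $s\le i\le J$, the function $\chi_i\psi$ is orthogonal to all eigenfunctions of $L_{\Omega_i}$ with eigenvalue at most $40r_i^{-2}$. Then (2.5) gives $q[\psi]\ge-z\|\psi\|^2$. Since $C_c^\infty(X)$ is a form core, the min–max principle yields
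$$\mathcal N(z)\le n_s^{a_{\max}}(40)+\sum_{j=s+1}^Jm_j^{a_{\max}}(40). \tag{3.2}$$
The first term is finite and independent of $z$. By Lemma 3.6 and (3.1), the sum is at most $CJ+C'$. This proves (i).

Under the hypothesis of (ii) we have $C'=0$. Moreover $L^a\ge-\Delta-M|\mathcal I|$, because $\Sigma\le0$. Hence the first term in (3.2) is bounded by a structural constant, and (ii) follows. ∎

## 4. Reduction to Subsystems

### 4.1. Cells and Tubes

Fix $a\ne a_{\min}$, and let $\mathcal S=\{x\in X^a:1/4\le|x|\le1\}$. Let $\xi\in\mathcal S$. Since the family of subspaces is closed under sums, there is a largest $b\le a$ with $\xi^b=0$. Since $\xi\ne0$, we have $b<a$. Write
$$X^a=X^b\oplus Y,\qquad x=(w,y),$$
so that $\xi\in Y$. For $\delta=2^{-p}$ with $p\in\mathbb N$, define
$$U=\{y:|y-\xi|<\delta\},\qquad D=\{y:\operatorname{dist}(y,[\xi/2,\xi])<2\delta\},$$
where $[\xi/2,\xi]$ is the line segment. The *cell* and the *tube* at $\xi$ are
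$$Z=\{|w|<\delta\}\times U,\qquad T=\{|w|<2\delta\}\times D.$$

If $e\le a$ and $e\not\le b$, then $\xi^e\ne0$ by the maximality of $b$. We may therefore fix $p$ so large that $T\subset\{|x|<2\}$ and $|x^e|\ge\delta$ on $T$ for all such $e$. For $r\ge2^p$ it follows that
$$|V^a(x)-V^b(w)|\le Cr^{-2}\qquad\text{on }rT. \tag{4.1}$$
In particular, every $\psi\in H_0^1(rT)$ satisfies
$$q^a[\psi]\ge\int q^b[\psi(\cdot,y)]\,dy+\|\nabla_y\psi\|^2-Cr^{-2}\|\psi\|^2. \tag{4.2}$$
The first two terms on the right are nonnegative.

For each $\xi$ choose $0\le\zeta\in C_c^\infty(Z)$ that equals $1$ near $\xi$ and depends only on $|w|$ and $|y-\xi|$. By compactness, finitely many of these functions, $\zeta_1,\dots,\zeta_I$, satisfy $\sum_i\zeta_i^2\ge1$ on $\mathcal S$. Put
$$\eta_i=\zeta_i\Big/\max\Big\{1,\Big(\sum_l\zeta_l^2\Big)^{1/2}\Big\}.$$
These functions are Lipschitz, $0\le\eta_i\le1$, and $\sum_i\eta_i^2=1$ on $\mathcal S$. We denote the data of the $i$-th cell by $b_i$, $p_i$ and $U_i$. All of them are structural, and we will have $s\ge p_i$ for every $i$.

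### 4.2. Proof of Lemma 3.6

Let $\psi\in H_0^1(A_j)$ and $\psi_i=\eta_i(\cdot/r_j)\psi$. The map $\psi\mapsto(\psi_i)_i$ is an isometry in $L^2$. By (2.3) and (4.2),
$$q^a[\psi]\ge\sum_{i}\Big(\int q^{b_i}[\psi_i(\cdot,y)]\,dy+\|\nabla_y\psi_i\|^2\Big)-Cr_j^{-2}\|\psi\|^2.$$
This gives the lower bound on $L^a_{A_j}$.

The $i$-th bracket is the form of
$$L^{b_i}_{B_j}\otimes1+1\otimes(-\Delta_{r_jU_i}),$$
where $\Delta_{r_jU_i}$ is the Dirichlet Laplacian. Both summands are nonnegative. By scaling, $-\Delta_{r_jU_i}$ has at most $C(\lambda)$ eigenvalues up to $(\lambda+C)r_j^{-2}$. So the sum has at most $C(\lambda)\,n_j^{b_i}(\lambda+C)$ eigenvalues in that range. The min–max principle completes the proof. ∎

## 5. The Doubling Inequality

In this section $E\le\Sigma$ is arbitrary, and no constant depends on $E$.

### 5.1. Inward Transport of Positive States

For $a\ne a_{\max}$ and $\theta>0$ define
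$$S_j=S^a_j(\theta)=\exp\big(-\theta r_j^2L^a_{B_{j+1}}\big).$$
We call $\phi\ne0$ a *$(k,\lambda)$-state* if
$$0\le\phi\in H^1_0(B_k),\qquad q^a[\phi]\le\lambda r_k^{-2}\|\phi\|^2.$$
The next proposition says that such a state can be moved into smaller and smaller balls at a fixed cost per step.

**Proposition 5.1 (Inward Transport).** *For each $a\ne a_{\max}$ there is a structural integer $j_0(a)\ge0$ with the following property. For all $\theta,\lambda>0$ there are $\gamma=\gamma(\theta)\in(0,1]$ and $c(\theta,\lambda)>0$ such that*
$$\|S_jS_{j+1}\cdots S_k\phi\|\ge c(\theta,\lambda)\,\gamma^{k-j}\|\phi\| \tag{5.1}$$
*whenever $j_0(a)\le j\le k$ and $\phi$ is a $(k,\lambda)$-state.*

**Remark 5.2.** It is essential that $\gamma$ does not depend on $\lambda$. In Section 5.2 we choose $\lambda$ in terms of $\gamma$.

*Proof.* We use induction on $a$. For $a=a_{\min}$, the operator $L^a$ is the number $-E\ge0$, and the hypothesis reads $-Er_k^2\le\lambda$. The product in (5.1) is then at least $e^{-4\theta\lambda/3}$. So we can take $\gamma=1$ and $j_0=0$.

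Now let $a\ne a_{\min}$, and assume the statement for all $b<a$. Put $j_0(a)=\max_i\,(j_0(b_i)+p_i)$. Constants in this proof may depend on $\theta$.

**Step 1: States with much mass in the outer shell.** Assume $\|\phi\|_{A_k}^2\ge\frac12\|\phi\|^2$. For some $i$, the function $\psi=\eta_i(\cdot/r_k)\phi$ satisfies
$$0\le\psi\le\phi,\qquad\|\psi\|^2\ge\|\phi\|^2/(2I).$$
We drop the index $i$ from the data of this cell and write $\nu=\dim Y$. By (2.4) and (4.2),
$$\int q^b[\psi(\cdot,y)]\,dy+\|\nabla_y\psi\|^2\le\lambda_*r_k^{-2}\|\psi\|^2,\qquad\lambda_*=C(1+\lambda). \tag{5.2}$$

We claim that $\bar\psi(w)=\int\psi(w,y)\,dy$ is a low-energy state of the subsystem $b$. Splitting the Fourier transform at frequency $\sqrt{2\lambda_*}/r_k$, as in the proof of Nash's inequality, gives for functions $f$ on $Y$
$$\|f\|_2^2\le\frac{r_k^2}{2\lambda_*}\|\nabla f\|_2^2+C\lambda_*^{\nu/2}r_k^{-\nu}\|f\|_1^2.$$
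Apply this to $f=\psi(w,\cdot)\ge0$, integrate over $w$, and use (5.2). The result is
$$\|\psi\|^2\le C\lambda_*^{\nu/2}r_k^{-\nu}\|\bar\psi\|^2. \tag{5.3}$$
Since $q^b\ge0$, its square root is a seminorm. The Minkowski and Cauchy–Schwarz inequalities, followed by (5.2) and (5.3), give
$$q^b[\bar\psi]\le|r_kU|\int q^b[\psi(\cdot,y)]\,dy\le C\lambda_*^{1+\nu/2}r_k^{-2}\|\bar\psi\|^2.$$
Also $\bar\psi$ vanishes for $|w|\ge\delta r_k=r_{k-p}$. Thus $\bar\psi$ is a $(k-p,\lambda')$-state for $b$, with $\lambda'=C\lambda_*^{1+\nu/2}$.

Next we move $y$ along the tube. Let $l\ge j_0(a)$. The set $r_lT$ lies in $B_{l+1}$, and it is the product of $r_lD$ with the ball $B_{l-p+1}\subset X^b$. Write $S'_l=S^b_{l-p}(4^p\theta)$. Monotonicity in the domain and (4.1) give, on nonnegative functions,
$$S_l\ge e^{-C\theta}\,S_l'\otimes\exp\big(\theta r_l^2\Delta_{r_lD}\big).$$
The Dirichlet heat kernel of the convex set $D$ is continuous and strictly positive. The closures of $U$ and $\frac12U$ are compact subsets of $D$. By scaling, there is therefore $c_1>0$ such that every $f\ge0$ satisfies
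$$S_lf\ge c_1r_l^{-\nu}\Big(S_l'\int_{r_lU}f(\cdot,y)\,dy\Big)\otimes\mathbf 1_{r_{l-1}U}.$$
Iterating this for $l=k,k-1,\dots,j$ yields, with $c_2=c_12^{-\nu}|U|$,
$$S_j\cdots S_k\psi\ge c_1c_2^{k-j}r_j^{-\nu}\big(S_j'\cdots S_k'\bar\psi\big)\otimes\mathbf 1_{r_{j-1}U}.$$
We take norms and apply the induction hypothesis for $b$, with parameters $4^p\theta$ and $\lambda'$. Let $\gamma_b$ be the corresponding constant. By (5.3) and $r_k\ge r_j$,
$$\|S_j\cdots S_k\phi\|\ge c(\lambda)\,(c_2\gamma_b)^{k-j}r_j^{-\nu/2}\|\bar\psi\|\ge c(\lambda)\,(c_2\gamma_b)^{k-j}\|\phi\|.$$
There are finitely many cells. So (5.1) holds for these states, with some $\gamma_1\in(0,1]$ that is independent of $\lambda$.

**Step 2: States with little mass in the outer shell.** Assume $\|\phi\|^2_{A_k}<\frac12\|\phi\|^2$. Let $\chi=1$ on $B_{k-2}$ and $\chi=0$ outside $B_{k-1}$, with $\chi=\cos\big(\frac\pi2(|x|/r_{k-2}-1)\big)$ in between. Apply (2.3) to $\chi$ and $\sqrt{1-\chi^2}$, and use $q\ge0$. This gives
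$$q[\chi\phi]\le(\lambda+20)\,r_k^{-2}\|\phi\|^2,\qquad\|\chi\phi\|^2\ge\tfrac12\|\phi\|^2.$$
So the Rayleigh quotient of $\chi\phi$ is at most $(2\lambda+40)r_k^{-2}$. Put
$$\phi'=\exp\big(-\theta r_k^2L_{B_{k-1}}\big)(\chi\phi).$$
Then $0\le\phi'\le S_k\phi$. By the spectral theorem, the semigroup does not increase the Rayleigh quotient. Hence $\phi'$ is a $(k-1,\lambda/2+10)$-state. Jensen's inequality for the spectral measure gives
$$\|\phi'\|\ge2^{-1/2}e^{-\theta(2\lambda+40)}\|\phi\|.$$

**Step 3: Conclusion.** Starting from any $(k,\lambda)$-state, apply Step 2 as long as its hypothesis holds and the index is at least $j$. After $i$ applications we have a $(k-i,\,2^{-i}\lambda+20)$-state $\phi_i$ with
$$\phi_i\le S_{k-i+1}\cdots S_k\phi,\qquad\|\phi_i\|\ge e^{-4\theta\lambda}\gamma_2^i\|\phi\|,\qquad\gamma_2=2^{-1/2}e^{-80\theta}.$$
If $i$ reaches $k-j+1$, we are done. Otherwise Step 1 applies to $\phi_i$ with parameter $\lambda+20$. In both cases (5.1) holds with $\gamma=\min\{\gamma_1,\gamma_2\}$. ∎

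We now fix $s\ge1$ larger than every $j_0(a)$ and every $p_i$, including those belonging to $a_{\max}$.

### 5.2. Proof of Lemma 3.7

It suffices to prove the inequality for $E<\Sigma$ with a constant independent of $E$, and then let $E\uparrow\Sigma$. For $E<\Sigma$, the form $q$ is equivalent to the squared $H^1$-norm.

Take $\theta=1$ in Proposition 5.1, and choose $\sigma\ge2$ with $2^{-\sigma}\le(\gamma/4)^2$. Define
$$W=r_j^{-2}\sum_{l\ge j}2^{-(\sigma+1)(l-j)}\mathbf 1_{B_l},\qquad\mu=\inf_{\psi\ne0}\frac{q[\psi]+K_j[\psi]}{\langle\psi,W\psi\rangle}.$$
Since $\langle\psi,W\psi\rangle\ge2^{1-\sigma}K_{j+1}[\psi]$, it is enough to bound $\mu$ from below by a structural constant. We may assume $\mu\le1$.

The function $W$ is bounded and tends to zero at infinity, so the infimum is attained. Replacing a minimizer by its modulus, we obtain $v\ge0$ with
$$Lv=\mu Wv-g,\qquad g=r_j^{-2}\mathbf 1_{B_j}v. \tag{5.4}$$

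**Step 1: Choice of a scale.** The numbers $M_l=2^{-\sigma(l-j)}\|v\|_{B_l}^2$, $l\ge j$, tend to zero. Let $M_k$ be the largest of them. Then
$$\langle v,Wv\rangle\le2r_j^{-2}M_k\le2r_k^{-2}\|v\|_{B_k}^2,\qquad\|v\|^2_{B_{k+1}}\le2^\sigma\|v\|_{B_k}^2. \tag{5.5}$$
Let $0\le\chi\le1$ equal $1$ on $B_k$ and $0$ outside $B_{k+1}$, with $|\nabla\chi|\le1/r_k$. By (2.2), (5.4) and (5.5),
$$q[\chi v]\le\langle v,Wv\rangle+r_k^{-2}\|v\|^2_{B_{k+1}}\le(2+2^\sigma)\,r_k^{-2}\|\chi v\|^2.$$
So $\chi v$ is a $(k+1,\lambda)$-state with the structural constant $\lambda=4(2+2^\sigma)$. Since $v\ge\chi v$, Proposition 5.1 gives
$$\|S_{j-1}\cdots S_{k+1}v\|\ge c\,\gamma^{k-j+2}\|v\|_{B_k}. \tag{5.6}$$

**Step 2: An upper bound for the same quantity.** By (5.4) we have $Lv\ge-g$. Hence
$$S_lv\le e^{-r_l^2L}v=v-\int_0^{r_l^2}e^{-tL}Lv\,dt\le v+g_l,\qquad g_l=\int_0^{r_l^2}e^{-tL}g\,dt.$$
Here $\|g_l\|\le4^{l-j}\|v\|_{B_j}$. Each $S_l$ is a positivity preserving contraction, and the range of $S_{j-1}$ lies in $L^2(B_j)$. Iteration therefore yields
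$$\|S_{j-1}\cdots S_{k+1}v\|\le\|v\|_{B_j}+\sum_{l=j-1}^{k+1}\|g_l\|\le4^{k-j+2}\|v\|_{B_j}. \tag{5.7}$$

**Step 3: Conclusion.** From (5.6), (5.7) and the choice of $\sigma$,
$$\|v\|^2_{B_j}\ge c\,(\gamma/4)^{2(k-j)}\|v\|_{B_k}^2\ge cM_k.$$
Using $q[v]\ge0$ and (5.5), we conclude that
$$\mu\ge\frac{K_j[v]}{\langle v,Wv\rangle}\ge\frac c2.\qquad∎$$

## 6. Counting with Determinants

We return to $E=\Sigma$ and fix $a\ne a_{\min},a_{\max}$.

### 6.1. A Gap on a Fixed Ball

The following lemma is what makes $\mathcal A$ independent of the potentials. Its proof uses Moser's logarithmic test function [14].

**Lemma 6.1.** *Let $B=B_{s+1}$. There is $\beta_0>0$, depending on the potentials, such that $q[\psi]\ge\beta_0K_{s+1}[\psi]$ for all $\psi\in H^1(X^a)$ with $\int_B\psi=0$.*

*Proof.* Otherwise there are $\psi_n$ with $\|\psi_n\|_B=1$, $\int_B\psi_n=0$ and $q[\psi_n]\to0$. By Lemma 3.7 the sequence is bounded in $L^2_{\rm loc}$. By (2.4) and form boundedness it is bounded in $H^1_{\rm loc}$. A subsequence converges in $L^2_{\rm loc}$ to some $\psi$. The limit is positive on a subset of $B$ of positive measure, and negative on another.

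The positive parts $\psi_n^+$ converge weakly in $H^1_{\rm loc}$ to $u=\psi^+$. Since $q[\psi_n]=q[\psi_n^+]+q[\psi_n^-]$ and $q\ge0$, we have $q[\psi_n^+]\to0$. The Cauchy–Schwarz inequality for $q$ then shows that $q[u,f]=0$ for every compactly supported $f\in H^1$.

Take $f=\eta^2/(u+\epsilon)$, where $\epsilon>0$ and $\eta\in C_c^\infty$ equals $1$ on $B$. This gives
$$\int_B\big|\nabla\log(1+u/\epsilon)\big|^2\le4\int|\nabla\eta|^2+2\int|V^a-\Sigma|\,\eta^2,$$
and the right side does not depend on $\epsilon$. The function $\log(1+u/\epsilon)$ vanishes on a fixed subset of $B$ of positive measure. By Poincaré's inequality it stays bounded in $L^2(B)$ as $\epsilon\to0$. This is impossible, because it tends to infinity wherever $u>0$. ∎

### 6.2. Proof of Lemma 3.8

**Step 1: A substitute for $K_j$ of finite rank.** Let $\Lambda>0$, to be fixed below. For $i\ge s$, let $\Pi_i$ be the spectral projection of $L_{\Omega_i}$ for $[0,\Lambda r_i^{-2}]$. Define the forms
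$$P_i[\psi]=\|\Pi_i\chi_i\psi\|^2,\qquad Q_j=r_j^{-2}\sum_{i=s}^jP_i.$$
For $i>s$ the rank of $P_i$ is at most $m_i(\Lambda)$, and the rank of $P_s$ is at most $n_s(\Lambda)$. Moreover,
$$Q_j\le K_j,\qquad Q_{j+1}=\tfrac14Q_j+r_{j+1}^{-2}P_{j+1}. \tag{6.1}$$

By the spectral theorem,
$$\|\chi_i\psi\|^2\le P_i[\psi]+\Lambda^{-1}r_i^2\,q[\chi_i\psi].$$
Let $j\ge s+1$. We multiply by $r_j^{-2}$, sum over $s\le i\le j$, and use $\sum_{i\le j}\chi_i^2=1$ on $B_{j-1}$. To the last term we apply (2.4) with $f_i=(r_i/r_j)\chi_i$. These functions satisfy
$$\sum_if_i^2\le1,\qquad\sum_i|\nabla f_i|^2\le Cr_j^{-2}\mathbf 1_{B_j}.$$
We obtain
$$\tfrac14K_{j-1}\le Q_j+C_1\Lambda^{-1}(q+K_j). \tag{6.2}$$
By Lemma 3.7, $q+K_{l+1}\le C_2(q+K_l)$ for all $l\ge s$. We fix
$$\Lambda=\max\{8C_1C_2,\ 2C_1(4\lambda+1)\}$$
and draw two consequences from (6.2).

First, (6.2) gives $K_{j-1}\le4Q_j+\frac12(q+K_{j-1})$, and therefore $q+K_{j-1}\le8(q+Q_j)$. Using Lemma 3.7 twice,
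$$K_{j+1}\le C_3\big(q+\tfrac14Q_j\big),\qquad C_3=32C_2^2. \tag{6.3}$$
Together with Lemma 3.7, this also shows that $q+\frac14Q_j$ is positive definite.

Second, let $F_{j-1}$ be the span of the eigenfunctions counted by $n_{j-1}(\lambda)$. On $F_{j-1}$ we have $K_j=\frac14K_{j-1}$ and $q\le4\lambda K_j$. So (6.2) gives $K_j\le2Q_j$ there, and hence
$$q\le8\lambda\,Q_j\qquad\text{on }F_{j-1}. \tag{6.4}$$

**Step 2: The change of the determinant from one scale to the next.** Restrict all forms to the finite-dimensional space $F=F_s+\dots+F_J$. We may assume $F\ne\{0\}$. With respect to a fixed basis of $F$, define for $j\ge s+1$
$$d_j=\log\det(q+Q_j),\qquad d_j'=\log\det\big(q+\tfrac14Q_j\big).$$
The quotient of two such determinants is the product of the eigenvalues of one form relative to the other. These eigenvalues obey the min–max principle.

By (6.1), $q+Q_{j+1}$ exceeds $q+\frac14Q_j$ by the form $r_{j+1}^{-2}P_{j+1}$. This form has rank at most $m_{j+1}(\Lambda)$, and it is bounded by $K_{j+1}$. So (6.3) gives
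$$d_{j+1}-d_j'\le m_{j+1}(\Lambda)\log(1+C_3). \tag{6.5}$$

All eigenvalues of $q+Q_j$ relative to $q+\frac14Q_j$ are at least $1$. Let $j\le J+1$. By (6.4), at least $n_{j-1}(\lambda)$ of them are no smaller than $(8\lambda+1)/(8\lambda+\frac14)$. Hence
$$d_j-d_j'\ge c(\lambda)\,n_{j-1}(\lambda). \tag{6.6}$$

Subtract (6.6) from (6.5) and sum over $s+1\le j\le J+1$. The left sides telescope, and we get
$$c(\lambda)\sum_{j=s}^Jn_j(\lambda)\le\log(1+C_3)\sum_{j=s+2}^{J+2}m_j(\Lambda)+d_{s+1}-d_{J+2}. \tag{6.7}$$

**Step 3: The total decrease.** Let $\epsilon=4^{-J}$. Then $Q_{J+2}\ge\epsilon Q_{s+1}$, so
$$d_{J+2}\ge\log\det(q+\epsilon Q_{s+1}).$$
The eigenvalues of $q+\epsilon Q_{s+1}$ relative to $q+Q_{s+1}$ lie in $[\epsilon,1]$. At most
$$\rho=n_s(\Lambda)+m_{s+1}(\Lambda)$$
of them differ from $1$. By Lemma 6.1 and $Q_{s+1}\le K_{s+1}$, all but at most one of them are at least $\beta=\beta_0/(1+\beta_0)$. Therefore
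$$d_{s+1}-d_{J+2}\le J\log4+\rho\log(1/\beta).$$
The last term does not depend on $J$. Inserting this into (6.7) proves the lemma in general.

Under the hypothesis of Theorem 3.1(ii) we have $L\ge-\Delta-M|\mathcal I|$, so $\rho\le C(\lambda)$. In that case we use instead the bound $d_{s+1}-d_{J+2}\le\rho J\log4$, which gives $C'=0$. ∎

## 7. Arbitrary Permutation Symmetry

*Proof of Theorem 3.4.* Take $E=\Sigma_\pi$, and define $n_j^a$ and $m_j^a$ within the symmetry sectors. In its sector, $q^a\ge0$ for $a\ne a_{\max}$. Constants may now depend on $\pi$ and on the potentials.

We first check that Lemma 3.6 remains valid. Enlarge the finite family $(\zeta_i)$ of Section 4.1 by its images under $G^a$, so that $\sum_i\zeta_i^2$ is $G^a$-invariant. The group $G^{b_i}\subset G^a$ acts orthogonally on $w$ and trivially on $y$. Hence $\eta_i$ is $G^{b_i}$-invariant, and $\psi_i(\cdot,y)$ lies in the sector of $H^{b_i}$. The inequality (4.2) uses only the lower bound on the tails. So the proof of Lemma 3.6 applies unchanged. The $\chi_i$ are radial, so (3.2) holds for $\mathcal N_\pi$ as well.

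If $\psi\in H_0^1(B_j)$, only the terms with $i\le j+1$ appear in (2.5). For these, $r_j^{-2}\le4r_i^{-2}$. The min–max principle gives
$$n_j^a(\lambda)\le n_s^a(4\lambda+40)+\sum_{i=s+1}^{j+1}m_i^a(4\lambda+40).$$
Let $\#a$ be the number of clusters of $a$. We have $n_j^{a_{\min}}\le\dim\pi$. Lemma 3.6 and induction then give $n_j^a(\lambda)=O(j^{N-\#a})$. In particular $m_j^{a_{\max}}(40)=O(j^{N-2})$, and (3.2) yields the claim. ∎

## Appendix A. A System with $|\log z|^2$ Bound States

*Proof of Proposition 3.5.* For three particles on the line we have $X=\mathbb R^2$. Write $x=(w,y)$, where $w$ is the rescaled relative coordinate of one pair. Let
$$g(t)=\cos^2(\pi t)+e^{-\varepsilon t}.$$
Choose a smooth positive even function $u$ on $\mathbb R$ with $u(w)=w^{1/2}g(\log w)$ for $w\ge1$. The pair potential is $V=u''/u$, and the other two pair potentials vanish.

For $w\ge1$ we have $V=w^{-2}(g''/g-\frac14)$. Since
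$$-4\pi^2\le g''/g\le(2\pi^2+\varepsilon^2)e^{\varepsilon t},$$
the potential obeys the required bounds. The operator $h=-\partial_w^2+V$ has the form $\int u^2|(\phi/u)'|^2\,dw\ge0$. Therefore $\Sigma=0$. We take
$$H=h-\partial_y^2-\kappa(1+|x|^2)^{-1},$$
where the strength $\kappa$ of the three-body force is chosen below.

For $k\ge1$ let $\phi_k(w)=w^{1/2}\cos^2(\pi\log w)$ on $\{w>0:|\log w-k|<\frac12\}$, and let $\phi_k=0$ elsewhere. Then $\|\phi_k\|^2\ge ce^{2k}$. On this interval $\phi_k/u=1-e^{-\varepsilon t}/g$ with $t=\log w$. Moreover $|g'/g|\le\pi e^{\varepsilon t/2}+\varepsilon$. Hence
$$\langle\phi_k,h\phi_k\rangle=\int_{k-1/2}^{k+1/2}e^{-2\varepsilon t}\big(\varepsilon+g'/g\big)^2\,dt\le Ce^{-\varepsilon k}.$$

Fix a nonzero $f\in C_c^\infty(1,2)$. Consider the functions $\phi_k(w)f(e^{-l}y)$, for integers $k,l$ with
$$1\le k\le l\le(1+\varepsilon/2)k.$$
Their supports overlap only in null sets, and $1+|x|^2\le Ce^{2l}$ on each support. The Rayleigh quotient of $H$ in such a function is at most
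$$Ce^{-(2+\varepsilon)k}+Ce^{-2l}-c\kappa e^{-2l}.$$
This is less than $-e^{-2l}$ if $\kappa$ is large. For small $z$, at least $c(\varepsilon)|\log z|^2$ of the pairs $(k,l)$ satisfy $e^{-2l}\ge z$. The min–max principle gives the result. ∎
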